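\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\pdeg}{\operatorname{P-deg}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Var}{\operatorname{Var}}

\title{On the Probabilistic Degree of Boolean Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A formula of size $s$ is computed exactly by a polynomial of degree $s$. Golovnev, Kulikov and Williams (ITCS 2021) hypothesized that for De Morgan formulas, a probabilistic polynomial of degree $s^{1-\delta}$ suffices for some $\delta>0$. From this hypothesis they derived a depth reduction for formulas of super-cubic size.

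We prove the hypothesis. Over the integers, and hence over every field, De Morgan formulas of size $s$ have probabilistic degree at most $6s^{0.97}$. The saving does not depend on special properties of AND and OR. For every finite set of gates over a finite alphabet there is an $\alpha>0$ such that formulas of size $s$ have $\eps$-error probabilistic degree $O(s^{1-\alpha}\log^{\alpha}(1/\eps))$. In particular, every regular language has probabilistic degree $O(n^{1-\Omega(1)})$, including the word problems of non-solvable groups.

The depth reduction is now unconditional for formulas of size $n^{3.03}$. We also obtain a function in $\mathsf{E}^{\mathsf{NP}}$ whose formulas need $n^{1.02}$ AND gates even when XOR gates are free. The stronger conjecture of degree $O(\sqrt s)$ for De Morgan formulas remains open. We do reach the optimal exponent $1/2$ for branching programs of width four and for all solvable automata.
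\end{abstract}

\section{Introduction}\label{sec:intro}

The polynomial method of Razborov~\cite{Raz87} and Smolensky~\cite{Smo87} replaces a circuit by a random polynomial of low degree that is likely to be right on each input. It is governed by the following measure.

\begin{definition}[probabilistic degree]
Let $R$ be a field or the ring $\Z$. An \emph{$\eps$-error probabilistic polynomial} over $R$ for $f:\zo^n\to\zo$ is a random $P\in R[x_1,\dots,x_n]$ such that $\Pr[P(x)\ne f(x)]\le\eps$ for each $x\in\zo^n$. The \emph{$\eps$-error probabilistic degree} of $f$ over $R$ is the least $d$ for which some such $P$ always has degree at most $d$. We write $\pdeg_\eps(f)$ for this quantity over $\Z$.
\end{definition}

An upper bound on $\pdeg_\eps(f)$ holds over all fields at once, and in particular over $\mathbb{R}$ and $\F_2$.

Good upper bounds are known for single gates. Tarui~\cite{Tar93} and Beigel, Reingold and Spielman~\cite{BRS91} gave degree $O(\log n\cdot\log(1/\eps))$ for the OR of $n$ bits. Bhandari, Harsha, Molli and Srinivasan~\cite{BHMS} improved this over the reals to $O(\log\binom{n}{\le\log(1/\eps)})$. They also showed that this is nearly optimal among hyperplane covering polynomials. Alman and Williams~\cite{AW15} gave degree $O(\sqrt{n\log(1/\eps)})$ for every symmetric function.

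The main use of these constructions is to compose them. A union bound over the gates then costs a logarithmic factor at every level. This is harmless at constant depth, and the loss can be reduced for formulas~\cite{RS19}. It is fatal for formulas of arbitrary depth whose gates have constant fan-in, because such a gate has no logarithmic factor to spare. What, then, is the probabilistic degree of a formula of size $s$?

Golovnev, Kulikov and Williams~\cite{GKW} raised this question for De Morgan formulas, that is, formulas of binary AND and OR gates over literals (see also~\cite{SV21}). They conjectured that degree $O(\sqrt s)$ suffices over $\F_2$, as it does for pointwise real approximation~\cite{Rei11}. They verified this for balanced trees with one gate type per layer, which have either short minterms or short maxterms. That argument does not extend: the formula $x_1\vee(x_2\wedge(x_3\vee\cdots))$ has both a minterm and a maxterm of size about $s/2$.

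They further showed that \emph{any} bound $O(s^{1-\delta})$ with $\delta>0$ would give a depth reduction for formulas of size $n^{3+\Omega(1)}$, which lie beyond the reach of the known explicit lower bounds. To our knowledge, no bound of this form has been proved.

We prove one for a much larger class of formulas.

\begin{definition}[formulas over a finite basis]
A \emph{finite basis} $\calB$ consists of a finite alphabet $\Sigma$ and finitely many gates $\Sigma^j\to\Sigma$, $j\ge1$. A \emph{$\calB$-formula} is a rooted tree with gates from $\calB$ at its internal nodes. Each leaf is a $\Sigma$-valued function of a single input bit. The \emph{size} of the formula is its number of leaves. It \emph{computes} $f:\zo^n\to\zo$ if $f(x)$ is a function of the value at the root.
\end{definition}

\begin{theorem}[probabilistic degree of formulas]\label{thm:main}
For every finite basis $\calB$ there is an $\alpha>0$ with the following property. If $f$ is computed by a $\calB$-formula of size $s$, then
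\[
\pdeg_{1/3}(f)\le 6s^{1-\alpha},
\qquad\text{and}\qquad
\pdeg_\eps(f)=O_{\calB}\!\left(s^{1-\alpha}\log^{\alpha}(1/\eps)\right)\quad\text{for all }\eps\in(0,1/3].
\]
One can take $\alpha=0.03$ for De Morgan formulas, and $\alpha=0.02$ for formulas over all binary Boolean gates.
\end{theorem}

Like the bound of~\cite{BHMS} for OR, this bound passes smoothly into the exact degree as $\eps$ approaches $2^{-s}$. Its first consequence is that the depth reduction of~\cite{GKW} needs no hypothesis.

\begin{corollary}[depth reduction]\label{cor:depth}
There is a $\gamma>0$ such that the following holds for large $n$. Every De Morgan formula of size $n^{3.03}$ on $n$ variables is pointwise within $1/3$ of a real linear combination of $2^{n^{1-\gamma}}$ Boolean functions, each of degree at most $n^{1-\gamma}$ over $\F_2$.
\end{corollary}

Since the alphabet is arbitrary, the theorem also covers models that can compute parity. For these models pointwise approximation gives no polynomial saving at all. They include the word problems of non-solvable groups, which are complete for $\mathsf{NC}^1$~\cite{Bar89}.

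\begin{corollary}[branching programs]\label{cor:bp}
For every $w$ there is an $\alpha>0$ such that layered branching programs of width $w$ and length $s$ have $\pdeg_{1/3}=O_w(s^{1-\alpha})$. In particular, every regular language has probabilistic degree $O(n^{1-\alpha})$ on inputs of length $n$, for some $\alpha>0$ depending on the language.
\end{corollary}

A third consequence is a lower bound. Consider formulas over $\{\wedge,\oplus\}$ in which only the AND gates are counted. The exact degree gives a linear lower bound in this model, and we are not aware of an earlier superlinear one.

\begin{corollary}[formulas with free XOR gates]\label{cor:xor}
There is a function in $\mathsf{E}^{\mathsf{NP}}$ that, for infinitely many input lengths $n$, has no formula over $\{\wedge,\oplus\}$ with fewer than $n^{1.02}$ binary AND gates.
\end{corollary}

Theorem~\ref{thm:main} does not settle the $O(\sqrt s)$ conjecture \cite[Open Problem~1.2]{GKW}, and our exponents are far from $1/2$. For general bases no exponent below $1/2$ is possible. Indeed, over any field, counting modulo one of the primes $2$ and $3$ requires degree $\Omega(\sqrt s)$~\cite{Smo87}. Our second result attains the exponent $1/2$ for a class that contains these counting functions.

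\begin{theorem}[solvable automata]\label{thm:solvable}
Fix a finite automaton whose transition monoid has only solvable subgroups. Suppose $f(x)$ is determined by the state it reaches on a word of length $s$, each letter of which is a function of $O(1)$ bits of $x$. Then
\[
\pdeg_{1/3}(f)\le\sqrt s\cdot2^{O(\sqrt{\log s\log\log s})}.
\]
In particular, this holds for layered branching programs of width $4$ and length $s$.
\end{theorem}

The proof of Theorem~\ref{thm:main} draws on several earlier ideas.
\begin{itemize}
\item Any function on $k$ bits has probabilistic degree $k/2+O(\sqrt k)$, by interpolation on a Hamming ball with a random centre. This is folklore, and interpolation on a range of likely inputs is also central to~\cite{ABFR94,AW15}.
\item A constant saving at each level of a tree compounds to a polynomial saving, as in randomized game-tree evaluation~\cite{SW86}.
\item Multiplying series of successive corrections and truncating only the product resembles Smolyak's sparse grids~\cite{Smo63} and Sherstov's robust polynomials~\cite{She13}.
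\end{itemize}
The new ingredient is a representation that is always exact but whose degree, on a given input, is a random variable. It lets the constant savings compound without any union bound.

\paragraph{Organization:} Section~\ref{sec:prelim} collects notation and tools. The shorter proof, that of Theorem~\ref{thm:solvable}, is in Section~\ref{sec:solvable}. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and does not depend on Section~\ref{sec:solvable}. The corollaries are derived in Section~\ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation:} Logarithms are to base $2$, and $z_+=\max\{z,0\}$. For an element $\gamma$ of a finite set $\Gamma$, let $\e(\gamma)\in\Z^\Gamma$ be its indicator vector. A \emph{polynomial map} is a vector of integer polynomials, and its degree is the largest degree of a coordinate. If $g:\zo^n\to\Gamma$ depends on at most $s$ bits, then multilinear interpolation writes $\e(g(x))$ as a polynomial map of degree at most $s$.

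Cutting a formula into pieces produces formulas with a missing subtree, so we work with these throughout.

\begin{definition}[contexts]
A \emph{context} over $\calB$ is a $\calB$-formula that may have one extra leaf, called the \emph{hole}. The hole does not count towards the size. On input $x$, the value $\Phi(x)$ of a context $\Phi$ is the map $\Sigma\to\Sigma$ that sends the symbol placed in the hole to the symbol at the root. If there is no hole, this map is constant.
\end{definition}

Given $\calB$, let $\Gamma$ be the set of all maps that occur as values of contexts, and put $Q=|\Gamma|$. Let $r\ge2$ be an upper bound on the fan-in of the gates. For the full binary basis, $r=2$ and $Q=4$. A De Morgan context is monotone in its hole, so there $r=2$ and $Q=3$.

The next lemma is a standard tree decomposition, in the style of~\cite{Spi71,Tal14}. We include the proof because we need the pieces to partition the leaves exactly.

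\begin{lemma}[decomposition]\label{lem:cut}
Let $\Phi$ be a context of size $s$, and let $1\le m\le s$ be an integer. There are $N\le2rm$ contexts $\Phi_1,\dots,\Phi_N$, of sizes $s_1,\dots,s_N$, and a function $F:\Gamma^N\to\Gamma$ such that
\[
1\le s_i\le s/m,\qquad\sum_is_i=s,\qquad\Phi(x)=F(\Phi_1(x),\dots,\Phi_N(x))\ \text{ for all }x.
\]
\end{lemma}

\begin{proof}
Visit the nodes from the leaves upwards. Mark a node if more than $s/m$ ordinary leaves below it can reach it without passing through a previously marked node. Different marked nodes are charged to disjoint sets of leaves, so at most $m-1$ nodes are marked. Next mark the hole, if there is one, and close the marked set under least common ancestors. There are now at most $2m-1$ marked nodes, and none is an ordinary leaf.

Delete the marked nodes. The top node of each remaining component is the root or a child of a marked node. Hence there are at most $1+r(2m-1)\le2rm$ components. The top node was not marked, so each component has at most $s/m$ ordinary leaves.

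At most one edge leads down from a component to a marked node. Otherwise the least common ancestor of two marked nodes would lie inside the component. Turning this edge into a hole makes the component a context.

The values of these contexts determine $\Phi(x)$, by evaluating the marked gates from the bottom up. Components with no ordinary leaf do not depend on $x$, and we absorb them into $F$.
\end{proof}

The following two results are used only for Theorem~\ref{thm:solvable}.

\begin{lemma}[\cite{AW15}]\label{lem:aw}
Every symmetric $f:\zo^n\to\zo$ has $\pdeg_\eps(f)=O(\sqrt{n\log(1/\eps)})$.
\end{lemma}

\begin{lemma}[\cite{KR65}]\label{lem:kr}
Let $A$ be a finite automaton whose transition monoid has only solvable subgroups. Then $A$ is simulated by a \emph{cascade} over the same alphabet, in the following sense.
\begin{itemize}
\item The states of the cascade are the tuples $(u_1,\dots,u_k)\in S_1\times\dots\times S_k$.
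\item On reading a letter $a$, each $u_j$ is acted on by an element $\varphi_j(a,u_1,\dots,u_{j-1})$ of a monoid $M_j$.
\item Each $M_j$ is either a cyclic group acting on itself, or the \emph{reset monoid}, which consists of the identity and the two constant maps on $\zo$.
\item For a suitable start state, the state of $A$ after any word is a fixed function of the state of the cascade after that word.
\end{itemize}
\end{lemma}

\section{Upper bound for solvable automata}\label{sec:solvable}

Applying Lemma~\ref{lem:aw} to one level of the cascade after another gives degree about $s^{k/2}$. We avoid this by splitting the word recursively into short sequences of blocks. The cost of the lower levels is then added to the cost of a block, and is not multiplied by it.

\begin{claim}\label{clm:product}
Let $M$ be a fixed cyclic group or the reset monoid. Let $2\le K\le s$. There is a random polynomial map of degree $O(\sqrt{K\log s})$ that, given any $\e(g_1),\dots,\e(g_K)$ with $g_b\in M$, outputs the indicator vector of the composite of $g_1,\dots,g_K$ with probability at least $1-s^{-3}$.
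\end{claim}

\begin{proof}
Suppose $M=\Z_p$, and represent its elements by $0,\dots,p-1$. Then $\sum_bg_b$ is the sum of the $(p-1)K$ bits $[g_b\ge a]$ with $1\le a<p$. Each of these bits is linear in $\e(g_b)$. Each output coordinate is a symmetric function of the bits.

In the reset monoid, the composite is the identity exactly when every $g_b$ is. The indicator that it is the constant $c$ equals
\[
\sum_b\,[g_b=c]\cdot\bigwedge_{b'>b}[g_{b'}=\mathrm{id}].
\]
In both cases we apply Lemma~\ref{lem:aw} to $O(K)$ symmetric functions, with error $\Theta(s^{-4})$ for each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
We may assume that $s$ is large. Take the cascade of Lemma~\ref{lem:kr}. Put
\[
H=\left\lceil\sqrt{\log s/\log\log s}\right\rceil,\qquad K=\lceil s^{1/H}\rceil,
\]
and let $B=O(\sqrt{K\log s})$ bound the degrees in Claim~\ref{clm:product}.

Let $I\subseteq[s]$ be an interval and let $u\in S_1\times\dots\times S_{j-1}$. Let $T_j(I,u)\in M_j$ be the total action on level $j$ while the letters in $I$ are read, when the lower levels start in state $u$. We build a random polynomial map for each $\e(T_j(I,u))$, by induction on $j$ and then on $|I|$. Let $\Delta_j(h)$ be the largest degree used at level $j$ for $|I|\le K^h$.

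If $|I|\le1$, we use an exact polynomial map. Its degree is at most a constant $d_0$.

If $K^{h-1}<|I|\le K^h$, split $I$ into $K$ consecutive, possibly empty, blocks $I_b$ of length at most $K^{h-1}$. Let $u^{(b)}$ be the state of the lower levels at the start of $I_b$. The action of this block on level $j$ is given by
\[
\e\big(T_j(I_b,u^{(b)})\big)=\sum_{u'}\,[u^{(b)}=u']\cdot\e\big(T_j(I_b,u')\big).
\]
The indicator $[u^{(b)}=u']$ is a product of $j-1$ factors. The $i$th factor is linear in the indicator vector of the level-$i$ action of the part of $I$ that precedes $I_b$. We feed the $K$ resulting vectors into Claim~\ref{clm:product}. This gives
\[
\Delta_j(h)\le B\Big(\Delta_j(h-1)+\sum_{i<j}\Delta_i(h)\Big),\qquad\Delta_j(0)\le d_0.
\]
We sample one map from Claim~\ref{clm:product} for each of the $O(s^2)$ triples $(j,I,u)$. On any fixed $x$, all of them are right on their intended inputs with probability $1-O(1/s)$.

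Let $a_j=\max_{h\le H}\Delta_j(h)/B^h$. The recurrence gives $a_j\le d_0+HB\sum_{i<j}a_i$, and so $\sum_ja_j\le kd_0(1+HB)^{k-1}$. The indicator of each final state of the cascade is a product of $k$ factors, one from each level. Therefore
\[
\pdeg_{1/3}(f)\le kd_0(1+HB)^{k-1}B^H\le\sqrt s\cdot2^{O(\sqrt{\log s\log\log s})}.
\]

Finally, a layer of a width-$4$ program is a map $[4]\to[4]$ that depends on at most four input bits. Every subgroup of the monoid of all such maps embeds in the symmetric group on four points, and so is solvable.
\end{proof}

\section{Upper bound for formulas}\label{sec:main}

We now allow arbitrary gates. The induction is carried out on the following objects, in which a formal variable $t$ keeps track of degree.

\begin{definition}[graded representation]\label{def:graded}
A \emph{graded representation} of $g:\zo^n\to\Gamma$ is a finite sum
\[
G(x;t)=\sum_{j\ge0}G_j(x)\,t^j
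\]
in which each $G_j$ is a polynomial map to $\Z^\Gamma$ of degree at most $j$, and $G(x;1)=\e(g(x))$ for every $x\in\zo^n$. Its \emph{cost} at $x$ is
\[
\cost_G(x)=\max\{j:G_j(x)\ne0\}.
\]
\end{definition}

Write $G_{\le d}=\sum_{j\le d}G_j$. This polynomial map has degree at most $d$, and
\begin{equation}\label{eq:trunc}
\cost_G(x)\le d\quad\Longrightarrow\quad G_{\le d}(x)=\e(g(x)).
\end{equation}
So a graded representation may have very high degree, as long as its high-degree terms usually vanish at the input in question. Theorem~\ref{thm:main} will follow from the next statement.

\begin{theorem}\label{thm:cost}
For every finite basis there is an $\alpha>0$ such that every context $\Phi$ of size $s\ge1$ has a random graded representation $G$ satisfying, for all $x\in\zo^n$,
\[
\E[\cost_G(x)]\le2s^{1-\alpha}\qquad\text{and}\qquad\Var[\cost_G(x)]\le\big(2s^{1-\alpha}\big)^2.
\]
One can take $\alpha=0.03$ for the De Morgan basis and $\alpha=0.02$ for the full binary basis.
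\end{theorem}

We outline the argument in Section~\ref{sec:outline} and give the proof in Section~\ref{sec:proof}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:error}.

\subsection{Proof outline}\label{sec:outline}

Consider a complete $k$-ary tree of arbitrary Boolean gates, for a large constant $k$. Guess the $k$ inputs of a gate at random and expand the gate as a multilinear polynomial around the guess. A term survives only if it involves no correctly guessed input. So about half the degree suffices. If this could be done at each of the $h$ levels, the degree would drop from $k^h$ to about $(k/2)^h$.

Each gate, however, would fail with constant probability. Amplifying it enough for a union bound would cost far more than the factor $2$ that was gained. We therefore never discard a term in the middle of the construction. Instead we alternate two operations on graded representations.

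\begin{description}
\item[Composing.] When independent representations are substituted into any function, their costs add. If there are many small pieces, the sum of their costs is concentrated. It then rarely exceeds a threshold $D$ that is only slightly above the bound on its mean.
\item[Guessing.] Collect all terms of cost at most $D$ into a single term. Write it as a random guess of the value, which is free, plus a correction of cost $D$. If the guess is right and the threshold was not exceeded, the cost falls to zero. This removes nearly a $1/Q$ fraction of the bound on the expected cost.
\end{description}

Guessing destroys concentration, and composing restores it. One round of the two operations shrinks the pieces by a constant factor and saves a constant factor in cost. The total saving is therefore polynomial.

\subsection{Proof of Theorem~\ref{thm:cost}}\label{sec:proof}

The two operations are captured by the following propositions.

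\begin{proposition}[composing]\label{prop:compose}
Let $G^{(1)},\dots,G^{(N)}$ be graded representations of $g_1,\dots,g_N:\zo^n\to\Gamma$, and let $F:\Gamma^N\to\Gamma$ be arbitrary. Then $F(g_1,\dots,g_N)$ has a graded representation $G$ with
\[
\cost_G(x)\le\sum_{i=1}^N\cost_{G^{(i)}}(x)\qquad\text{for all }x.
\]
\end{proposition}

\begin{proposition}[guessing]\label{prop:guess}
Let $U,\mu,v,\lambda>0$, and let $G$ be a random graded representation of $g:\zo^n\to\Gamma$, where $|\Gamma|=Q$. Suppose that for each $x$ there is a random variable $T\ge\cost_G(x)$ with $\E[T]\le\mu U$ and $\Var[T]\le vU^2$. Then $g$ has a random graded representation $G'$ such that, for all $x$,
\begin{align*}
\E[\cost_{G'}(x)]&\le\left[(\mu+\lambda)\left(1-\frac{1-v/\lambda^2}{Q}\right)+\frac{v}{4\lambda}\right]U,\\
\Var[\cost_{G'}(x)]&\le\left(\frac{\mu+\lambda}{2}+\sqrt v\right)^2U^2.
\end{align*}
\end{proposition}

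We first derive the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
We choose an integer $m\ge2$ and reals $\lambda>0$ and $\alpha\in(0,1/4]$ so that the quantities
\[
\mu=(2rm)^{\alpha},\qquad v=m^{2\alpha-1}
\]
satisfy
\begin{equation}\label{eq:params}
(\mu+\lambda)\left(1-\frac{1-v/\lambda^2}{Q}\right)+\frac{v}{4\lambda}\le1
\qquad\text{and}\qquad
\frac{\mu+\lambda}{2}+\sqrt v\le1.
\end{equation}
The choices are as follows.
\begin{itemize}
\item \emph{De Morgan basis} ($r=2$, $Q=3$). Take $m=10^4$, $\lambda=0.05$ and $\alpha=0.03$. Then $\mu<1.38$ and $v<1.75\cdot10^{-4}$. The first expression in \eqref{eq:params} is less than $1.43\cdot0.69+0.001<1$.
\item \emph{Full binary basis} ($r=2$, $Q=4$). Take $m=10^4$, $\lambda=0.05$ and $\alpha=0.02$. Then $\mu<1.24$ and $v<1.5\cdot10^{-4}$. The first expression is less than $1.29\cdot0.765+0.001<1$.
\item \emph{Any finite basis.} Take $m=(16Q)^4$, $\lambda=1/(8Q)$ and $\alpha=\log(1+\lambda)/\log(2rm)$. Then $\mu=1+\lambda$ and $v\le m^{-1/2}=\lambda^2/4$. The first expression is at most $(1+\frac1{4Q})(1-\frac3{4Q})+\frac1{128Q}<1$.
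\end{itemize}
In all three cases $\mu+\lambda<1.5$ and $\sqrt v\le1/16$, which gives the second inequality in \eqref{eq:params}.

We now use induction on $s$. Put $U=2s^{1-\alpha}$.

Suppose $s\le m$. Let $G$ be $t^s$ times the exact polynomial map for $\e(\Phi(x))$. Its cost is $s$ at every input, so the variance is zero. Also $s\le m^\alpha s^{1-\alpha}\le U$, since $m^\alpha\le\mu\le2$.

Suppose $s>m$. Apply Lemma~\ref{lem:cut} to obtain $N\le2rm$ pieces $\Phi_i$ of sizes $s_i\le s/m<s$. Sample a representation $G^{(i)}$ of each piece from the induction hypothesis, independently. Combine them by Proposition~\ref{prop:compose} into a representation $G$ of $\Phi$.

Fix $x$, and let $T=\sum_i\cost_{G^{(i)}}(x)$, so that $T\ge\cost_G(x)$. By concavity and $\sum_is_i=s$,
\[
\E[T]\le2\sum_is_i^{1-\alpha}\le2N^{\alpha}s^{1-\alpha}\le\mu U.
\]
The summands of $T$ are independent. This is so even if the pieces share variables, because $x$ is fixed. Hence
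\[
\Var[T]\le4\sum_is_i^{2-2\alpha}\le4\,(s/m)^{1-2\alpha}\sum_is_i=vU^2.
\]
By Proposition~\ref{prop:guess} and \eqref{eq:params}, $\Phi$ has a random graded representation whose cost at every $x$ has mean at most $U$ and variance at most $U^2$.
\end{proof}

It remains to prove the two propositions.

\begin{proof}[Proof of Proposition~\ref{prop:compose}]
Write $G^{(i)}[\gamma]$ for the coordinate of $G^{(i)}$ indexed by $\gamma$, and define
\[
G(x;t)=\sum_{(\gamma_1,\dots,\gamma_N)\in\Gamma^N}\e\big(F(\gamma_1,\dots,\gamma_N)\big)\prod_{i=1}^NG^{(i)}[\gamma_i](x;t).
\]
The property that the coefficient of $t^j$ has degree at most $j$ in $x$ is preserved by sums and products. At $t=1$ and $x\in\zo^n$, the product equals $1$ for the tuple $(g_1(x),\dots,g_N(x))$ and $0$ for every other tuple. So $G$ is a graded representation of $F(g_1,\dots,g_N)$.

For fixed $x$, the $i$th factor has degree at most $\cost_{G^{(i)}}(x)$ in $t$. The bound on the cost follows.
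\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:guess}]
Put $D=(\mu+\lambda)U$ and $d=\lfloor D\rfloor$. These do not depend on $x$. Choose $\gamma\in\Gamma$ uniformly and independently of everything else, and define
\[
G'(x;t)=\e(\gamma)+t^d\big(G_{\le d}(x)-\e(\gamma)\big)+\sum_{j>d}G_j(x)\,t^j.
\]
The degree conditions of Definition~\ref{def:graded} hold, and $G'(x;1)=G(x;1)$. So $G'$ is a graded representation of $g$.

Fix $x$, and write $\tau=\cost_{G'}(x)$ and $Y=(T-D)_+$. We always have
\begin{equation}\label{eq:tau}
0\le\tau\le\max\{D,T\}=D+Y.
\end{equation}
Call the outcome \emph{good} if $T\le D$ and $\gamma=g(x)$. In a good outcome the integer $\cost_G(x)$ is at most $d$. The last sum in $G'(x;t)$ then vanishes, and by \eqref{eq:trunc} so does the middle term. Thus $\tau=0$ in a good outcome, and
\begin{equation}\label{eq:mean}
\E[\tau]\le D\,(1-\Pr[\text{good}])+\E[Y].
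\end{equation}

Let $Z=T-\E[T]$, so that $Y\le(Z-\lambda U)_+$. By Chebyshev's inequality, $\Pr[T>D]\le v/\lambda^2$. Hence
\[
\Pr[\text{good}]\ge\frac{1-v/\lambda^2}{Q}.
\]
The inequality $(z-a)_+\le z^2/(4a)$, valid for all real $z$ and $a>0$, gives $\E[Y]\le vU/(4\lambda)$. Substituting these two bounds into \eqref{eq:mean} proves the bound on the mean.

For the variance, \eqref{eq:tau} gives $|\tau-D/2|\le D/2+Y$. Moreover $\E[Y^2]\le\E[Z^2]\le vU^2$. By the triangle inequality in $L^2$,
\[
\Var[\tau]\le\E\big[(\tau-D/2)^2\big]\le\big(D/2+\sqrt v\,U\big)^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:error}

Regard the formula as a context $\Phi$ with no hole. Then $f(x)$ is the sum of a fixed set of coordinates of $\e(\Phi(x))$. So it is enough to compute this vector.

Take $G$ from Theorem~\ref{thm:cost}. By Markov's inequality and \eqref{eq:trunc}, the map $G_{\le6s^{1-\alpha}}$ is wrong at any given $x$ with probability at most $1/3$. This proves the first assertion.

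Amplifying this polynomial as a whole would cost a factor $\log(1/\eps)$. To obtain $\log^\alpha(1/\eps)$, we amplify smaller pieces and let them share one degree budget.

\begin{claim}\label{clm:tail}
Let $d\ge1$ be an integer. Suppose $g:\zo^n\to\Gamma$ has a random polynomial map of degree at most $d$ that equals $\e(g(x))$ with probability at least $15/16$ at each $x$. Then $g$ has a random graded representation $G$ such that, for each $x$, we have $\cost_G(x)\le(2\kappa+1)d$ for a random variable $\kappa\ge0$ with $\E[2^\kappa]\le2$.
\end{claim}

\begin{proof}
For $0\le j<n$, take $2j+1$ independent copies of the map. Let $V_j$ be obtained by applying the multilinear polynomial for majority to them, coordinate by coordinate. Let $V_n$ be the exact multilinear map for $\e(g(x))$, and put $V_{-1}=0$.

Fixing $j+1$ inputs of the majority polynomial to the same bit makes it identically equal to that bit. So, as in~\cite{HS19}, $V_j(x)$ is right whenever $j+1$ copies are right, whatever values the other copies take. Hence
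\[
\Pr[V_j(x)\ne\e(g(x))]\le2^{2j+1}\,16^{-(j+1)}=4^{-j}/8.
\]
Since $\deg V_j\le(2j+1)d$, the sum
\[
G=\sum_{j=0}^n(V_j-V_{j-1})\,t^{(2j+1)d}
\]
is a graded representation of $g$.

Let $\kappa$ be the least nonnegative index such that $V_j(x)$ is right for all $j\ge\kappa$. The terms with $j>\kappa$ vanish at $x$, so $\cost_G(x)\le(2\kappa+1)d$. If $\kappa=j+1$, then $V_j(x)$ is wrong. Therefore
\[
\E[2^\kappa]\le1+\sum_{j\ge0}2^{j+1}\,4^{-j}/8=3/2.\qedhere
\]
\end{proof}

Let $L=\lceil\log(1/\eps)\rceil$. If $L>s$, the exact polynomial already has degree at most $s\le s^{1-\alpha}L^\alpha$. Otherwise apply Lemma~\ref{lem:cut} with $m=L$. This gives $N\le2rL$ pieces, each of size at most $s/L$.

By Theorem~\ref{thm:cost}, Markov's inequality and \eqref{eq:trunc}, every piece satisfies the hypothesis of Claim~\ref{clm:tail} with
\[
d=\lceil32(s/L)^{1-\alpha}\rceil.
\]
Sample the representations given by the claim independently, and combine them by Proposition~\ref{prop:compose}. The cost at $x$ is at most $d(N+2\sum_i\kappa_i)$, where the $\kappa_i$ are independent. By Markov's inequality applied to $2^{\sum_i\kappa_i}$,
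\[
\Pr\Big[\sum_i\kappa_i>N+L\Big]\le2^N\cdot2^{-(N+L)}\le\eps.
\]
So truncating at degree $d(3N+2L)=O(r\,s^{1-\alpha}L^\alpha)$ gives error at most $\eps$. \qed

\section{Consequences}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:depth}]
Golovnev, Kulikov and Williams \cite[Section~3, Theorem~3.4]{GKW} prove the following. Suppose De Morgan formulas of size $\ell$ have $1/3$-error probabilistic polynomials over $\F_2$ of degree $O(\ell^{1-\delta})$. Then for every $\beta<\delta/(1-\delta)$ there is a $\gamma>0$ such that formulas of size $O(n^{3+\beta})$ have the representation stated in the corollary.

Theorem~\ref{thm:main} supplies the hypothesis with $\delta=0.03$. We take $\beta=0.03<3/97$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bp}]
Take $\Sigma=[w]$ and the single gate $(u,v_1,\dots,v_w)\mapsto v_u$. Use one such gate for each layer. Its first input is the current node. Its input $v_j$ is a leaf giving the successor of the $j$th node of the layer, which is a function of one input bit. With one more leaf for the start node, this is a formula of size $ws+1$, and Theorem~\ref{thm:main} applies. A finite automaton reading $n$ letters is a branching program of constant width and length $O(n)$.
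\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:xor}]
Viola~\cite{Vio20} proved that some $f\in\mathsf{E}^{\mathsf{NP}}$ has constant-error probabilistic degree $\Omega(n/\log^2n)$ over $\F_2$ for infinitely many $n$ (see also~\cite{BHPT20}).

Suppose a formula over $\{\wedge,\oplus\}$ with $a$ AND gates computes $f$ at such a length. Removing the AND gates leaves at most $2a+1$ parts, one at the root and one at each input of an AND gate. Each part computes the XOR of an affine form in $x$ and the outputs of some AND gates.

Replace each affine form by a new variable. The result is a formula over the full binary basis with at most $2a+1$ leaves. Apply Theorem~\ref{thm:main} to it, reduce modulo $2$, and substitute the affine forms back. This does not increase the degree, so
\[
6(2a+1)^{0.98}=\Omega(n/\log^2n).
\]
Since $1/0.98>1.02$, we get $a\ge n^{1.02}$ once $n$ is large.
\end{proof}

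\end{document}
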